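\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RH}{\mathbb{RH}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dist}{dist}

\title[A closed fibered hyperbolic $5$-manifold]{Real Binary Octics and a Closed Hyperbolic $5$-Manifold That Fibers over the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Real binary octics with eight ordered, weighted real roots are parametrized by a polytope in real hyperbolic $5$-space. For suitable weights it is a compact arithmetic Coxeter polytope. We show that the associated orbifold has a finite manifold cover that fibers smoothly over the circle. Thus there exist closed hyperbolic $5$-manifolds that fiber over the circle. The proof does not use a computer.
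\end{abstract}

\maketitle

\section{Introduction}

By a \emph{weighted real binary octic} we mean a configuration of eight cyclically ordered points of the real projective line, carrying weights $\mu_i\in(0,1)$ whose sum is $2$. Fix the weights. The periods of Deligne--Mostow \cite{DM} and Thurston \cite{Thu} then identify the moduli space of these configurations with the interior of a polytope in real hyperbolic space $\RH^5$; see Bavard--Ghys \cite{BG}. Chu \cite{Chu}, using the method of Allcock--Carlson--Toledo \cite{ACT}, described the real moduli spaces for equal weights and obtained non-compact arithmetic $5$-orbifolds. Unequal weights can give compact orbifolds. This paper concerns the topology of one of them.

Closed hyperbolic $3$-manifolds that fiber over the circle were discovered by J{\o}rgensen \cite{Jor}, and Agol \cite{Ago08,Ago13} proved that every closed hyperbolic $3$-manifold has a fibered finite cover. In even dimensions the Euler characteristic rules out a fibration. Italiano--Martelli--Migliorini \cite{IMM} found the first examples in dimension five; these have cusps. Guo \cite{Guo} has recently given examples in dimension seven. Their compact counterparts are harder to reach, since the construction of \cite{IMM} uses a right-angled polytope, and there are no compact right-angled polytopes above dimension four. The homological methods of Kielak \cite{Kie20} and Fisher--Italiano--Kielak \cite{FIK} do apply to closed manifolds, but in high dimensions they yield finiteness properties of kernels and not fiber bundles. See \cite{Kie26} for a survey. To our knowledge, no closed hyperbolic manifold of dimension greater than three was known to fiber over the circle.

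We prove that \emph{there is a closed hyperbolic $5$-manifold that fibers over the circle} (Theorem \ref{thm:main}). It covers a moduli space of weighted real binary octics. A quotient of two linear forms defines a height function on this moduli space. After unfolding, its critical set consists of totally geodesic $3$-manifolds and of isolated points of index two and three. The isolated points are joined by a $12$-valent graph. The main step is to write down a cohomology class that selects a perfect matching of this graph, along which the isolated points can be cancelled. The $3$-manifolds are then removed by Kielak's form of Agol's virtual fibering theorem.

\section{A Moduli Space of Weighted Real Binary Octics as a Compact Quotient of $\RH^5$}

\subsection{The polytope and its faces}

Let $\tau=(1+\sqrt5)/2$. Consider the Vinberg diagram
\[
r_0\overset{4}{\text{---}}r_1\overset{5}{\text{---}}r_2\overset{3}{\text{---}}r_3\overset{4}{\text{---}}r_4\overset{3}{\text{---}}r_5\overset{5}{\text{---}}r_6\overset{4}{\text{---}}r_7,
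\]
with an additional dotted bond between $r_0$ and $r_7$. Precisely, let $A=(a_{ij})_{0\le i,j\le7}$ be the symmetric matrix with $a_{ii}=2$,
\[
(a_{01},a_{12},\ldots,a_{67})=-(\sqrt2,\ \tau,\ 1,\ \sqrt2,\ 1,\ \tau,\ \sqrt2),\qquad a_{07}=-\sqrt2\,\tau,
\]
and all other entries above the diagonal zero. The identity $\tau^2=\tau+1$ shows that $A$ annihilates the vector
\begin{equation}\label{eq:k}
(k_0,\ldots,k_7)=\bigl(\sqrt2,\ 2,\ 2\tau-2,\ 2\tau-4,\ \sqrt2(\tau-3),\ -2\sqrt2,\ -\sqrt2\,\tau,\ 0\bigr).
\end{equation}
By the symmetry $i\mapsto7-i$, it also annihilates $(k_7,\ldots,k_0)$.

\begin{definition}
A subset $S\subset\{0,\ldots,7\}$ is \emph{admissible} if it contains none of
\[
\{0,1,2\},\quad\{1,2,3,4\},\quad\{3,4,5,6\},\quad\{5,6,7\},\quad\{7,0\}.
\]
\end{definition}

None of these five subdiagrams is of finite type. The maximal connected admissible subdiagrams have types $B_2$, $H_3$, $F_4$, $H_3$, $B_2$. So $S$ is admissible exactly when its principal submatrix is positive definite. In particular $A$ has rank at most six, has a positive definite principal submatrix of size five, and is indefinite. Hence its signature is $(5,1)$.

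By Vinberg's existence theorem \cite{Vin85}, $A$ is the Gram matrix of outward normals $r_0,\ldots,r_7\in\R^{5,1}$ to a Coxeter polyhedron
\[
P=\{z\in\RH^5 : \ell_i(z)\ge0\text{ for all }i\},\qquad \ell_i(z)=-\langle z,r_i\rangle .
\]
Here $\RH^5$ is a sheet of the hyperboloid $\langle z,z\rangle=-1$. Write $F_i=P\cap\{\ell_i=0\}$. The faces of $P$ are the intersections $F_S=\bigcap_{i\in S}F_i$ with $S$ admissible, and $F_S$ has codimension $|S|$. Let $s_i$ be the reflection in $r_i$, and let $\Gamma=\langle s_0,\ldots,s_7\rangle$. The stabilizer of an interior point of $F_S$ is $\langle s_i:i\in S\rangle$. We call the translates of $P$ \emph{chambers}.

The polytope $P$ belongs to the classes enumerated by Im Hof \cite{ImH} and Tumarkin \cite{Tum}. We check directly what we need.

\begin{proposition}\label{prop:compact}
$P$ is compact, and $\Gamma$ is an arithmetic lattice defined over $\Q(\sqrt5)$.
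\end{proposition}

\begin{proof}
Arrange the blocks $\{0\},\{1,2\},\{3,4\},\{5,6\},\{7\}$ in a cycle. Then $S$ is admissible if and only if its complement meets at least one of any two consecutive blocks. Suppose that $S$ is admissible and $|S|=4$. If the complement meets three blocks, it meets one of them twice, and exactly those two elements can be added to $S$. If it meets four blocks, exactly the two elements whose blocks are not next to the missed block can be added. So every edge of $P$ has two vertices, and $P$ is compact \cite{Vin85}.

The entries of $A$ are totally real algebraic integers, and its cyclic products generate $\Q(\sqrt5)$. The leading principal minors of the submatrix indexed by $\{1,\ldots,6\}$ are
\[
2,\quad 3-\tau,\quad 4-2\tau,\quad 2-2\tau,\quad -2\tau,\quad -2\tau .
\]
All become positive under $\sqrt5\mapsto-\sqrt5$. Vinberg's criterion \cite{Vin67} gives arithmeticity.
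\end{proof}

\subsection{The interior of $P$ parametrizes weighted real binary octics}\label{sec:moduli}

This is an instance of the construction of Bavard--Ghys \cite{BG}. It is not needed for the existence of the fibration.

Put $v_i=(k_{7-i},k_i)\in\R^2$, with indices modulo $8$. One has
\[
a_{i,i+1}\det(v_i,v_{i+1})=-2\sqrt2\,\tau\quad\text{for all }i,
\]
and the signs in \eqref{eq:k} show that the $v_i$ turn once around the origin. Let $\pi\mu_i$ be the angle from $v_i$ to $v_{i+1}$. Consider convex octagons $\{w\in\R^2:w\cdot v_i\le x_i\text{ for all }i\}$, and put $z=\sum x_ir_i$. The vector $z$ determines the octagon up to translation. The area is $-\langle z,z\rangle/(4\sqrt2\,\tau)$, and the length of the $i$-th side is a fixed positive multiple of $\ell_i(z)$. So the interior of $P$ parametrizes these octagons up to translation and scaling. The Schwarz--Christoffel integral $\int\prod(t-t_i)^{-\mu_i}\,dt$ identifies them with the weighted real binary octics $(t_0,\ldots,t_7)$ modulo $\mathrm{PSL}_2(\R)$.

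\section{A Height Function on $\RH^5$}

\subsection{The height function and its critical set}

The bonds joining $r_0$ to $r_1$ and $r_6$ to $r_7$ have even labels. Hence there is a homomorphism $\rho:\Gamma\to\operatorname{Isom}(\R)$ with
\[
\rho(s_0)(t)=-t,\qquad\rho(s_7)(t)=2-t,\qquad\rho(s_1)=\cdots=\rho(s_6)=1 .
\]
Let $\sgn(\gamma)=\pm1$ be the linear part of $\rho(\gamma)$.

\begin{definition}
The \emph{height function} $h:\RH^5\to\R$ is given by
\[
h=\frac{\ell_0}{\ell_0+\ell_7}\quad\text{on }P,\qquad h(\gamma z)=\rho(\gamma)h(z)\quad\text{for }\gamma\in\Gamma .
\]
\end{definition}

The facets $F_0$ and $F_7$ are disjoint, and $h$ takes the values $0$ and $1$ on them. So $h$ is well defined and continuous. Its restriction $h_C$ to each chamber $C$ is smooth. In the affine chart $\ell_0+\ell_7=1$, the set $P$ is a convex polytope and $h_P$ is an affine function.

Exactly two vertices of $P$ lie on neither $F_0$ nor $F_7$. We name them, and the edge that joins them:
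\[
p=F_{\{1,2,4,5,6\}},\qquad q=F_{\{1,2,3,5,6\}},\qquad e=F_{\{1,2,5,6\}} .
\]

\begin{lemma}\label{lem:edges}\mbox{}
\begin{enumerate}
\item $0<h(p)<\frac12<h(q)<1$.
\item If a face of $P$ has positive dimension and lies in neither $F_0$ nor $F_7$, then the restriction of $h$ to it has no critical point.
\item At $p$, the three edges in $F_1\cap F_2$ ascend and the other two descend. At $q$, the three edges in $F_5\cap F_6$ descend and the other two ascend.
\end{enumerate}
\end{lemma}

\begin{proof}
The relations $\sum k_i\ell_i=\sum k_{7-i}\ell_i=0$ give
\[
\ell_0(p)=\sqrt2(2-\tau)\,\ell_3(p),\qquad \ell_7(p)=(3-\tau)\,\ell_3(p).
\]
So $0<\ell_0(p)<\ell_7(p)$. The symmetry $i\mapsto7-i$ exchanges $p$ with $q$ and $h$ with $1-h$. This proves (1).

If the affine function $h$ were constant on a face as in (2), all vertices of that face would have the same height in $(0,1)$. This contradicts (1).

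The set $\{1,2,4,5,6\}$ remains admissible when $1$ or $2$ is replaced by $0$, when $5$ or $6$ is replaced by $7$, and when $4$ is replaced by $3$. The corresponding edges from $p$ end on $F_0$, on $F_7$, and at $q$, respectively. This proves (3) at $p$, and the symmetry proves it at $q$.
\end{proof}

\begin{lemma}\label{lem:Z}
The set $\widetilde Z=\Gamma\cdot(F_{\{0,1\}}\cup F_{\{6,7\}})$ is a locally finite disjoint union of totally geodesic copies of $\RH^3$. The height is an integer on each of them.
\end{lemma}

\begin{proof}
Besides $F_0$ and $F_1$, the only facets meeting $F_{\{0,1\}}$ are $F_3,\ldots,F_6$. The roots $r_3,\ldots,r_6$ are orthogonal to $r_0$ and $r_1$. So the stabilizer of any point of $F_{\{0,1\}}$ preserves the subspace $\{\ell_0=\ell_1=0\}$, and near that point $\widetilde Z$ coincides with this subspace. The other ridge is symmetric.
\end{proof}

\subsection{A vector field along which the height increases}

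Call a vector $v$ at $z$ \emph{upward} if $dh_C(v)>0$ for every chamber $C$ containing $z$. This condition is open and convex. Along a curve with upward velocity, $h$ is strictly increasing.

The planes $E_-=\operatorname{span}(r_1,r_2)$ and $E_+=\operatorname{span}(r_5,r_6)$ are positive definite and orthogonal to each other. Write $z_\pm$ for the orthogonal projection of $z$ to $E_\pm$, and put
\[
Q(z)=|z_+|^2-|z_-|^2 .
\]
The geodesic $L=\{z_+=z_-=0\}$ contains $e$. Let $\partial$ be the Killing field that generates the translations along $L$, directed from $p$ to $q$. These translations fix $E_\pm$ pointwise, so $\partial(Q)=0$.

Near $p$ we use the orthogonal projection to $p^\perp$ as a chart, and near $q$ the projection to $q^\perp$. There are orthogonal splittings
\begin{equation}\label{eq:split}
p^\perp=E_-\oplus\operatorname{span}(r_4,r_5,r_6),\qquad
q^\perp=\operatorname{span}(r_1,r_2,r_3)\oplus E_+ .
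\end{equation}

\begin{proposition}\label{prop:field}
There is a smooth vector field $\xi$ on $\RH^5$ with $\gamma_*\xi=\sgn(\gamma)\,\xi$ for all $\gamma\in\Gamma$, such that:
\begin{enumerate}
\item $\xi$ vanishes on $\widetilde Z\cup\Gamma p\cup\Gamma q$ and is upward everywhere else.
\item Near $\widetilde Z$, one has $dh_C(\xi)\ge c\cdot\dist(\,\cdot\,,\widetilde Z)$ on every chamber $C$, for a constant $c>0$.
\item Near $p$ and near $q$, one has $\xi(u,v)=(-u,v)$ in the splittings \eqref{eq:split}.
\item Near $e$, one has $\xi(Q)>0$ away from $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each $z\in P$ we give a field near $z$ that has the required equivariance under the stabilizer of $z$. By that equivariance, inequalities for $dh_C$ need only be checked on $C=P$.

\emph{The case $z\in F_0\setminus F_1$.} Use $\grad\ell_0$. It is upward because $dh_P=d\ell_0/\ell_7$ at $z$.

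\emph{The case $z\in F_0\cap F_1$.} Put $t=\ell_0$ and $t'=\ell_0\circ s_1=\ell_0+\sqrt2\,\ell_1$, and use $\grad(tt')$. The roots $r_0$ and $s_1r_0$ are orthogonal. Thus $s_0$ changes the sign of $tt'$, and the other generators of the stabilizer preserve it. On $P$ we have $0\le t\le t'$, so $t'$ is comparable to the distance from $\widetilde Z$. Moreover
\[
dh_P(\grad(tt'))=2t'/\ell_7+O(t'^2).
\]
This gives (2). Points of $F_7$ are treated symmetrically, with the field reversed.

\emph{The case $z=p$ or $z=q$.} Use the field in (3). The tangent cone of $P$ at $z$ is the product of a simplicial cone in each summand of \eqref{eq:split}. By Lemma \ref{lem:edges}(3), $dh_P$ is negative on the edges of the first cone and positive on those of the second. So $dh_P(-u,v)$ is at least a positive multiple of $|u|+|v|$ near $z$. In our chart $Q$ is a quadratic form, and its derivative along this field is $2|z_+|^2+2|z_-|^2$.

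\emph{The case where $z$ is interior to $e$.} Use $\partial+\grad Q$. At $z$ this equals $\partial$, which is upward. The derivative of $Q$ along it is $|\grad Q|^2$, which is positive near $L$ and off $L$.

\emph{All other points.} By Lemma \ref{lem:edges}(2) there is an upward vector tangent to the open face through $z$. Extend it to a field near $z$ and average over the stabilizer.

Restrict each of these fields to a ball whose closure meets only those closed faces of the tessellation that contain its center. Finitely many such balls cover $P$. Transport their fields by $\sgn(\gamma)\gamma_*$ and combine them with a $\Gamma$-invariant partition of unity. Near each of $\widetilde Z$, $e$, $p$ and $q$, only balls centered on that set contribute. Since all the conditions are convex, (1)--(4) follow.
\end{proof}

\begin{lemma}\label{lem:orbits}
Suppose that the heights along a complete orbit of $\xi$ stay in a compact subset of $\R\setminus\Z$. Then the orbit is a vertex or an open edge of the graph $\Gamma e$. Conversely, each vertex and each open edge of $\Gamma e$ is an orbit.
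\end{lemma}

\begin{proof}
At a point of non-integer height, the stabilizer lies in $\ker(\sgn)$. Hence $\xi$ is tangent to the open face through the point. This proves the converse statement. It also shows that an orbit as in the lemma stays in one open face. After applying an element of $\Gamma$, and perhaps reversing time, we may assume that this is a face of $P$.

The height is constant on each limit set of the orbit, so the limit sets consist of zeros of $\xi$. A nonconstant orbit therefore runs from $p$ to $q$. By Proposition \ref{prop:field}(3), it lies in $F_1\cap F_2$ near $p$, and in $F_5\cap F_6$ near $q$. So its face is $e$.
\end{proof}

\section{A Cocycle That Pairs Off the Critical Vertices}\label{sec:cocycle}

Let $W=\langle s_1,\ldots,s_6\rangle$, and consider the connected graph $\Theta_0=W\cdot e$. The stabilizers of $p$, $q$ and $e$, in $W$ as well as in $\Gamma$, are
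\[
W_p=\langle s_1,s_2\rangle\times\langle s_4,s_5,s_6\rangle,\quad
W_q=\langle s_1,s_2,s_3\rangle\times\langle s_5,s_6\rangle,\quad
W_e=W_p\cap W_q .
\]
Every vertex has valence $120/10=12$. In this section the edge $we$ is oriented from $wp$ to $wq$.

\subsection{The cycles of the graph}

The orbit of $e$ under the dihedral group $\langle s_3,s_4\rangle$ is a cycle of length eight, with consecutive edges $e,\ s_3e,\ s_3s_4e,\ s_3s_4s_3e,\ldots$ We call its translates under $W$ the \emph{basic cycles}. The edges of a basic cycle are traversed alternately with and against their orientations. Thus opposite edges are traversed in the same sense.

\begin{lemma}\label{lem:cycles}
The basic cycles generate $H_1(\Theta_0;\Z)$.
\end{lemma}

\begin{proof}
Comparing Coxeter presentations shows that $W$ is the quotient of $W_p*_{W_e}W_q$ by the normal closure $R$ of $(s_3s_4)^4$. Since $W_p$ and $W_q$ inject into $W$, the group $R$ acts freely on the Bass--Serre tree of the amalgam. The quotient graph is $\Theta_0$. So $\pi_1(\Theta_0)\cong R$, and the conjugates of $(s_3s_4)^4$ correspond to the basic cycles.
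\end{proof}

\subsection{Icosahedral labels}

The group $\langle s_1,s_2,s_3\rangle$ is the symmetry group of a regular icosahedron. Let $I$ be its set of twelve vertices, and let $n_0\in I$ be a vertex with stabilizer $\langle s_1,s_2\rangle$. The vertex $s_3n_0$ is adjacent to $n_0$. An \emph{axis} is a pair $\{n,-n\}\subset I$.

The bond between $r_3$ and $r_4$ has an even label. So there are homomorphisms $\pi,\pi':W\to\langle s_1,s_2,s_3\rangle$ given by
\[
\pi(s_i)=s_i\ \ (i\le3),\qquad \pi(s_i)=1\ \ (i\ge4),\qquad \pi'(s_i)=\pi(s_{7-i}).
\]

\begin{definition}
The \emph{label} of the edge $we$ is $(\pi(w)n_0,\ \pi'(w)n_0)\in I\times I$.
\end{definition}

The following two facts are immediate from the definition.
\begin{itemize}
\item[(a)] Among the twelve edges at a vertex, one entry of the label is constant and the other runs through $I$.
\item[(b)] The labels around a basic cycle are
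\[
(n,m),\ (n',m),\ (n',m'),\ (n,m'),\ (n,m),\ (n',m),\ (n',m'),\ (n,m'),
\]
where $n'\ne\pm n$ and $m'\ne\pm m$.
\end{itemize}

\subsection{Construction of the cocycle}

Our cocycle can be viewed as a sum of co-oriented walls that join opposite edges of basic cycles. The use of co-oriented walls to fiber Coxeter groups is due to Jankiewicz--Norin--Wise \cite{JNW}, in the right-angled case.

\begin{proposition}\label{prop:cocycle}
There is a function $\sigma$ from the edges of $\Theta_0$ to $\{-1,0,1\}$ such that:
\begin{enumerate}
\item At each vertex, exactly one edge has $\sigma=1$ and exactly one has $\sigma=-1$.
\item As a $1$-cochain, $\sigma$ vanishes on every cycle of $\Theta_0$.
\item $\sigma$ is invariant under a subgroup $K$ of finite index in $W$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each axis $\alpha$, define a $1$-cochain $\kappa_\alpha$ with values in $\Z/2$ as follows. On an edge with label $(n,m)$, it is $1$ if neither $n$ nor $m$ lies in $\alpha$, and $0$ otherwise. Every label in a basic cycle occurs twice, so $\kappa_\alpha$ vanishes on basic cycles. By Lemma \ref{lem:cycles}, it is the coboundary of a function $T_\alpha$ from the vertices of $\Theta_0$ to $\Z/2$. This function is unique up to a constant, and we fix a choice.

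Call an edge \emph{diagonal} if both entries of its label $(n,m)$ lie in one axis $\alpha$. On such an edge $\kappa_\alpha$ is zero, so $T_\alpha$ has the same value $t$ at both ends. Put
\[
\sigma=(-1)^t\quad\text{if }m=n,\qquad\qquad\sigma=-(-1)^t\quad\text{if }m=-n.
\]
Put $\sigma=0$ on all other edges.

By (a), each vertex lies on exactly two diagonal edges. They have the same axis, and therefore the same value of $t$. One has $m=n$ and the other has $m=-n$. This proves (1).

Suppose that a basic cycle contains a diagonal edge with label $(n,m)$ and axis $\alpha$. The opposite edge has the same label. The three edges between them have labels $(n',m)$, $(n',m')$ and $(n,m')$, where $n',m'\notin\alpha$ by (b). Exactly one of these three has $\kappa_\alpha=1$. So $t$ changes, and the two opposite edges have opposite values of $\sigma$. They are traversed in the same sense, so their contributions cancel. Thus $\sigma$ vanishes on every basic cycle, and Lemma \ref{lem:cycles} gives (2).

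The finite-index subgroup $\ker\pi\cap\ker\pi'$ preserves labels. For each of the six axes, it therefore permutes the two functions $T_\alpha$ and $T_\alpha+1$. Let $K$ be the subgroup that fixes all of them. This proves (3).
\end{proof}

By (2) and (3), the sum of $\sigma$ along a path from a vertex $v$ to $wv$ depends only on $w\in K$. It defines a homomorphism $\psi_0:K\to\Z$.

\section{Removing the Zeros of the Vector Field}

\subsection{A first finite cover}

There is a retraction $r:\Gamma\to W$ that kills $s_0$ and $s_7$. Coxeter groups are virtually RFRS (residually finite rationally solvable), and subgroups of RFRS groups are RFRS \cite{Ago08,HW}. Choose a torsion-free, orientation-preserving RFRS subgroup $G$ of finite index in $\Gamma$, with
\[
G\subset\ker(\sgn)\cap r^{-1}(K).
\]
Then $M=G\backslash\RH^5$ is a closed hyperbolic manifold, and $\xi$ descends to it. Let $Z$ and $\Theta$ be the images in $M$ of $\widetilde Z$ and $\Gamma e$. By Lemma \ref{lem:Z}, $Z$ is a finite disjoint union of closed, totally geodesic $3$-manifolds. The set $\Theta$ is a finite graph disjoint from $Z$. Define two classes in $H^1(M;\Z)=\operatorname{Hom}(G,\Z)$ by
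\[
\varphi(g)=h(gz)-h(z),\qquad\psi=\psi_0\circ r .
\]

\begin{lemma}\label{lem:matching}
Orient the edges of $\Theta$ by $\xi$. Then $\psi|_\Theta$ is represented by a non-negative $1$-cochain $c$, and the edges with $c=0$ form a perfect matching of $\Theta$.
\end{lemma}

\begin{proof}
The map $\gamma e\mapsto r(\gamma)e$ is $r$-equivariant and sends each component of $\Gamma e$ isomorphically onto $\Theta_0$. The pullback of $\sigma$ is $G$-invariant, and it descends to a cochain representing $\psi|_\Theta$. On the component $\gamma\Theta_0$, the orientation by $\xi$ is $\sgn(\gamma)$ times the orientation of Section \ref{sec:cocycle}. So, in the orientation by $\xi$, each vertex still lies on exactly one edge with value $-1$.

Now add $1$ to the value on every edge. This does not change the class, since every edge runs from a lower vertex to an upper vertex, and the constant cochain $1$ is the coboundary of the indicator function of the upper vertices.
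\end{proof}

We call the closed edges with $c=0$ \emph{matched}. They are pairwise disjoint embedded arcs and contain all the vertices of $\Theta$.

\subsection{Invariant measures and fibrations}

Let $\zeta$ be a smooth vector field on a closed manifold. By a \emph{$\zeta$-measure} we mean a Borel probability measure invariant under its flow. The $\zeta$-measures form a weak-$*$ compact set. For a class $\theta$ represented by a closed $1$-form $\omega$, the number
\[
\theta(\mu)=\int\omega(\zeta)\,d\mu
\]
does not depend on $\omega$, and is continuous in $(\theta,\mu)$. We recall the criterion of Schwartzman \cite{Sch}.

\begin{lemma}\label{lem:schwartzman}
If a rational class $\theta$ satisfies $\theta(\mu)>0$ for every $\zeta$-measure $\mu$, then the manifold fibers smoothly over the circle.
\end{lemma}

\begin{proof}
Let $\omega_T$ be the average of the pullbacks of $\omega$ by the flow over the time interval $[0,T]$. It is closed and represents $\theta$. Suppose that, for arbitrarily large $T$, the function $\omega_T(\zeta)$ is non-positive at some point. A limit of the uniform measures on the corresponding orbit segments is then a $\zeta$-measure with $\theta(\mu)\le0$. Hence $\omega_T$ has no zeros for large $T$. A multiple with integer periods integrates to a submersion onto $\R/\Z$, which is a fiber bundle by compactness.
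\end{proof}

\subsection{Cancelling the isolated zeros}

Fix $0<\delta<h(p)$. Let $N\subset M$ be the compact set where $\dist(h,\Z)\ge\delta$. It is disjoint from $Z$, and the inequality is strict on $\Theta$. We reverse the flow along the matched edges, as in the classical cancellation of critical points \cite[\S5]{Mil}. Closed orbits may appear, but $\psi$ will be positive on them.

\begin{proposition}\label{prop:cancel}
There is a smooth vector field $\xi'$ on $M$, equal to $\xi$ outside a compact subset of $\{\dist(h,\Z)>\delta\}$, such that $\psi(\mu)>0$ for every $\xi'$-measure $\mu$ supported in $N$.
\end{proposition}

\begin{proof}
\emph{Step 1: a closed form.} On a thin tube about each unmatched edge, take a smooth nondecreasing function of the coordinate along the edge. Choose it to rise by the value of $c$ on that edge, to be locally constant outside a short stretch about the midpoint, and to have positive derivative at the midpoint. The differentials of these functions, extended by zero, give a closed form on a thin regular neighborhood of $\Theta$. By Lemma \ref{lem:matching}, it represents the restriction of $\psi$. After shrinking the neighborhood, it extends to a closed form $\beta$ on $M$ representing $\psi$. Thus
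\begin{itemize}
\item $\beta(\xi)\ge0$ on an open neighborhood $U$ of $\Theta$;
\item $\beta(\xi)>0$ at the midpoint of every unmatched edge;
\item $\beta=0$ near every matched edge.
\end{itemize}

\emph{Step 2: the modification.} Transport $L$, $Q$ and $\partial$ to a neighborhood of each matched edge by an element $\gamma\in\Gamma$, multiplying $Q$ and $\partial$ by $\sgn(\gamma)$. By Proposition \ref{prop:field}, the matched edges have disjoint compact neighborhoods, with union $D\subset U\cap\{\dist(h,\Z)>\delta\}$, on which $\beta=0$ and the following hold. Off $L$ we have $\xi(Q)>0$. On $L$ the field $\xi$ is a multiple of $\partial$, and this multiple is negative outside the matched edge.

For $j\ge1$, choose a smooth function $\lambda_j\ge0$ supported in the interior of $D$ and within distance $1/j$ of the matched edges. Make it so large on those edges that
\[
\xi_j=\xi-\lambda_j\,\partial
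\]
is a negative multiple of $\partial$ everywhere on $L\cap D$. Since $\partial(Q)=0$, we still have $\xi_j(Q)>0$ on $D\setminus L$.

It follows that $D$ contains no complete orbit of $\xi_j$. Indeed, $Q$ would be constant on a limit set of such an orbit. That limit set would lie in $L\cap D$, from which every orbit escapes.

\emph{Step 3: the orbits that stay in $N$.} We claim that the following hold for all large $j$.
\begin{itemize}
\item[(i)] Every complete orbit of $\xi_j$ in $N$ lies in $U$.
\item[(ii)] Every complete orbit of $\xi_j$ in $N$ contains a point where $\beta(\xi_j)>0$.
\end{itemize}
Suppose that $z_j$ lies on a complete orbit of $\xi_j$ in $N$, and that $z_j\to z$ along a subsequence. Then $z\in\Theta$. For otherwise Lemma \ref{lem:orbits} gives a compact segment of the $\xi$-orbit of $z$, forward or backward, that ends outside $N$ and misses $\Theta$. For large $j$ we have $\xi_j=\xi$ on a fixed neighborhood of this segment. So the orbit of $z_j$ also leaves $N$, which is a contradiction. This proves (i).

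By Step 2, every complete orbit of $\xi_j$ contains a point outside $D$. If (ii) fails for infinitely many $j$, choose the points $z_j\notin D$ on orbits that violate it. Their limit $z$ is then an interior point of an unmatched edge. A compact orbit segment joins $z$ to the midpoint of this edge and misses the matched edges. For large $j$, the orbit of $z_j$ therefore passes close to that midpoint, where $\beta(\xi_j)=\beta(\xi)>0$. This contradiction proves (ii).

Take $\xi'=\xi_j$ for one large $j$. Since $\beta=0$ on $D$, we have $\beta(\xi')\ge0$ on $U$. The support of a $\xi'$-measure is a union of complete orbits. If it lies in $N$, then (i) and (ii) show that $\beta(\xi')$ is non-negative on the support and positive at some point of it. Hence $\psi(\mu)>0$.
\end{proof}

\subsection{Fibering the three-dimensional critical manifolds}

We need a class close to $\psi$ that fibers all components of $Z$ at once. For a group $H$ and $\theta\in H^1(H;\R)$, the Novikov ring $\widehat{\Q H}^{\theta}$ consists of the formal sums of elements of $H$, with rational coefficients, whose support meets each set $\{\theta\le t\}$ in a finite set. We use the following result, in which the Linnell skew field of $G$ is denoted by $\mathcal D(G)$.

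\begin{theorem}[Kielak {\cite[Theorem 5.2]{Kie20}}]\label{thm:kielak}
Let $G$ be a finitely generated RFRS group. Let $C_*$ be a finite chain complex of finitely generated free $\Q G$-modules such that $\mathcal D(G)\otimes_{\Q G}C_*$ is acyclic; equivalently, all its $L^2$-Betti numbers vanish. Then there are a subgroup $H$ of finite index and an open set $\mathcal U=-\mathcal U\subset H^1(H;\R)$ such that the closure of $\mathcal U$ contains $H^1(G;\R)$, and $\widehat{\Q H}^{\theta}\otimes_{\Q H}C_*$ is acyclic for every $\theta\in\mathcal U$.
\end{theorem}

\begin{lemma}\label{lem:three}
There is a finite cover $M'\to M$ in which the pullback of $\psi$ is a limit of rational classes $\theta$ with the following property. On each component of the preimage $Z'$ of $Z$, the class $\theta$ is represented by a closed $1$-form without zeros.
\end{lemma}

\begin{proof}
Triangulate $Z$, and let $C_*$ be the rational simplicial chain complex of $\widetilde Z$. It is a finite free $\Q G$-complex. It is the direct sum of the complexes induced from the universal covers of the components of $Z$. Closed hyperbolic $3$-manifolds have vanishing $L^2$-Betti numbers, and induction preserves $L^2$-Betti numbers \cite[Theorems 1.62 and 1.35]{Luc}. So Theorem \ref{thm:kielak} applies. Let $M'=H\backslash\RH^5$. Rational classes are dense in $\mathcal U$, so it suffices to prove the property for a rational $\theta\in\mathcal U$.

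Let $J\subset H$ be the fundamental group of a component of $Z'$. The corresponding summand of $C_*$ gives $H_*(J;\widehat{\Q H}^{\pm\theta})=0$. Splitting a series into its terms inside and outside $J$ exhibits $\widehat{\Q J}^{\pm\theta}$ as a direct summand of $\widehat{\Q H}^{\pm\theta}$ over $\Q J$. Hence $H_*(J;\widehat{\Q J}^{\pm\theta})=0$.

Vanishing in degree zero shows that $\theta|_J\ne0$. Vanishing in degree one, for both signs, shows that $\ker(\theta|_J)$ is finitely generated; this is Sikorav's criterion, in the form given in \cite{Kie20}. By the theorem of Stallings \cite{Sta}, a nonzero rational class with finitely generated kernel on a closed hyperbolic $3$-manifold is a multiple of the class of a fibration over the circle. It is therefore represented by a closed form without zeros.
\end{proof}

\subsection{The fibration}

\begin{proposition}\label{prop:fibration}
$M'$ fibers smoothly over the circle.
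\end{proposition}

\begin{proof}
Lift $\xi'$, $\varphi$ and $\psi$ to $M'$, and let $N'$ be the preimage of $N$. The $\xi'$-measures supported in $N'$ form a compact set. They push forward to $\xi'$-measures supported in $N$, so $\psi$ is positive on them by Proposition \ref{prop:cancel}. Hence the same holds for all classes sufficiently near $\psi$. Choose such a class $\theta$ as in Lemma \ref{lem:three}.

\emph{Step 1: the final vector field.} Let $\omega$ be a closed form without zeros representing $\theta|_{Z'}$. Choose a vector field $\eta$ tangent to $Z'$ with $\omega(\eta)=1$. Extend it to $M'$, with support disjoint from $N'$ and inside the neighborhood in Proposition \ref{prop:field}(2).

Consider a chamber $C$ meeting $\widetilde Z$. The function $h_C$ is constant on each component of $C\cap\widetilde Z$, and these components are three-dimensional faces. So $dh_C(\eta)$ vanishes on them, and $|dh_C(\eta)|$ is at most a constant times the distance from $\widetilde Z$. By Proposition \ref{prop:field}(2), for small $\epsilon_1>0$ the field
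\[
\zeta=\xi'+\epsilon_1\eta
\]
is upward at every point outside $Z'$ with $\dist(h,\Z)\le\delta$. It equals $\epsilon_1\eta$ on $Z'$ and $\xi'$ near $N'$. Every $\zeta$-measure supported in the disjoint union $N'\cup Z'$ is a convex combination of $\zeta$-measures supported in the two pieces. Therefore
\begin{equation}\label{eq:theta}
\theta(\mu)>0\quad\text{for every $\zeta$-measure $\mu$ supported in }N'\cup Z'.
\end{equation}

\emph{Step 2: the class $\varphi$.} Choose a continuous nondecreasing function $\chi:\R\to\R$ with $\chi(t+1)=\chi(t)+1$ that is constant on $[\delta,1-\delta]$ and strictly increasing on $[-\delta,\delta]$. Put $\bar h=\chi\circ h$, and let $\Phi_t$ be the lift to $\RH^5$ of the flow of $\zeta$. By Step 1, $\bar h$ is nondecreasing along this flow. The function
\[
\Delta=\bar h\circ\Phi_1-\bar h
\]
descends to a continuous non-negative function on $M'$, which is positive outside $N'\cup Z'$.

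We have $\bar h(gz)=\bar h(z)+\varphi(g)$ for $g\in H$. So $\bar h$ differs from a primitive of a smooth form representing $\varphi$ by a continuous function on $M'$. By invariance of $\mu$, it follows that $\varphi(\mu)=\int\Delta\,d\mu$ for every $\zeta$-measure $\mu$. Hence
\begin{equation}\label{eq:phi}
\varphi(\mu)\ge0,\quad\text{with equality only if $\mu$ is supported in }N'\cup Z'.
\end{equation}

\emph{Step 3: conclusion.} The $\zeta$-measures with $\theta(\mu)\le0$ form a compact set. By \eqref{eq:theta} and \eqref{eq:phi}, $\varphi$ is positive on this set. So $\varphi+\epsilon_2\theta$ is positive on it for a small rational $\epsilon_2>0$. On all other $\zeta$-measures we have $\theta>0$ and $\varphi\ge0$. Thus $\varphi+\epsilon_2\theta$ is positive on every $\zeta$-measure, and Lemma \ref{lem:schwartzman} applies.
\end{proof}

\section{Summary of Results}

Proposition \ref{prop:compact}, Section \ref{sec:moduli} and Proposition \ref{prop:fibration} together give the main result.

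\begin{theorem}\label{thm:main}
Let $P\subset\RH^5$ be the Coxeter polytope whose diagram is a chain with labels $4,5,3,4,3,5,4$ and a dotted bond between its ends. Let $\Gamma$ be its reflection group.
\begin{enumerate}
\item $\Gamma$ is a cocompact arithmetic lattice defined over $\Q(\sqrt5)$, and $\Gamma\backslash\RH^5$ is the completion of a moduli space of weighted real binary octics.
\item $\Gamma$ has a torsion-free subgroup $H$ of finite index such that $H\backslash\RH^5$ is a closed orientable hyperbolic $5$-manifold that fibers smoothly over the circle.
\end{enumerate}
\end{theorem}

The consequences drawn in \cite{IMM} from cusped fibrations now have closed versions. We may take the fiber $F$ to be connected.

\begin{corollary}\mbox{}
\begin{enumerate}
\item There is a closed $4$-manifold $F$ such that $F\times\R$ has a complete hyperbolic metric whose limit set is the whole sphere $S^4$.
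\item $F$ is aspherical. Its fundamental group is a normal subgroup of a cocompact lattice in $\operatorname{Isom}(\RH^5)$ and is not word hyperbolic.
\item There are closed hyperbolic $5$-manifolds of arbitrarily large volume and bounded total Betti number.
\end{enumerate}
\end{corollary}

\begin{proof}
The infinite cyclic cover is $F\times\R$, so $F$ is aspherical. A nontrivial normal subgroup of $H$ has the same limit set as $H$. This proves (1).

The monodromy has infinite order in $\operatorname{Out}(\pi_1F)$, since $H$ contains no copy of $\Z^2$. A torsion-free word hyperbolic group with infinite outer automorphism group splits over a trivial or infinite cyclic subgroup \cite{Pau,BF}. By the Mayer--Vietoris sequence, the fundamental group of a closed aspherical $4$-manifold has no such splitting. This proves (2).

The finite cyclic covers all have fiber $F$. By the Wang sequence, their total Betti numbers are at most twice that of $F$. This proves (3).
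\end{proof}

\begin{remark}
The height function and the cocycle are explicit, but our use of Theorem \ref{thm:kielak} gives no bound on the index of $H$. The argument treats one commensurability class. It does not decide whether every closed hyperbolic $5$-manifold has a fibered finite cover.
\end{remark}

\end{document}
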